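\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\lbar}{\underline{\ell}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\inner}[2]{\langle #1, #2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Sharp Minkowski and Penrose inequalities]{Sharp Minkowski and Penrose inequalities via optimal transport on boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp Minkowski inequality for every $2$-convex domain in $\R^{n+1}$, $n\geq 3$, with no assumption of star-shapedness or outward minimality. More generally, for $k\leq n/2$ we obtain the sharp Alexandrov--Fenchel inequality between area and total $\sigma_k$-curvature on $(k+1)$-convex domains. The proof transports the boundary to the sphere with the nontwisted ambient quadratic cost, and controls the mass that is sent to the opposite side. A variant of the argument proves Penrose's 1973 inequality for convex null shells in Minkowski spacetime, in every dimension, with rigidity and a stability term.
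\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\R^{n+1}$ be a bounded open set with smooth boundary $\Sigma$, outward unit normal $\nu$, and shape operator $S=d\nu$. Write $\sigma_k$ for the $k$th elementary symmetric function of the eigenvalues. Recall that when $\Omega$ is convex, the \emph{Alexandrov--Fenchel inequalities} give
\begin{align}\label{eqn: AF}
\int_\Sigma\sigma_k(S)\geq\binom nk\abs{\Sn}^{\frac kn}\abs{\Sigma}^{1-\frac kn}.
\end{align}
The case $k=1$ is \emph{Minkowski's inequality}. This paper concerns two conjectured extensions of \eqref{eqn: AF}.

The first is to nonconvex domains. We call $\Omega$ \emph{$j$-convex} if $\sigma_1(S),\ldots,\sigma_j(S)\geq0$ on $\Sigma$. Guan and Li \cite{GL} proved \eqref{eqn: AF} for $k$-convex domains which are star-shaped. Chang and Wang \cite{CW1} dispensed with star-shapedness for $(k+1)$-convex domains, but obtained a smaller constant, and left open whether the sharp one holds.

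The second is to surfaces in Minkowski spacetime $(\R\times\R^{n+1},-dt^2+\abs{dx}^2)$. Let $K\subset\R^{n+1}$ be a convex body with smooth boundary, normal $\nu$, and shape operator $S$. The light rays $t\mapsto(t,y-t\nu(y))$, $y\in\partial K$, form a collapsing null shell. Following \cite{MS1}, a \emph{spacetime convex surface} is a cross section of such a shell, taken before the rays focus:
\begin{align}\label{eqn: shell}
\Sigma:\quad X(y)=(\tau(y),\,y-\tau(y)\nu(y)),\qquad\tau\in C^\infty(\partial K),\quad\Id-\tau S>0.
\end{align}
One null normal of $\Sigma$ is $\lbar:=(1,-\nu)$. Let $\ell$ be the other, normalized by $\inner{\ell}{\lbar}=-2$. If the shell carries null dust and $\Sigma$ is marginally trapped as seen from outside, then the mass of the shell is a constant multiple of the total null expansion $\int_\Sigma\Div_\Sigma\ell$. Penrose \cite{P} argued from cosmic censorship that this mass is bounded below in terms of $\abs\Sigma$. This was the original form of the Penrose inequality. In general dimension (see \cite{G, MS1}) the conjecture reads
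\begin{align}\label{eqn: Penrose}
\int_\Sigma\Div_\Sigma\ell\geq n\abs{\Sn}^{\frac1n}\abs{\Sigma}^{1-\frac1n},
\end{align}
and it reduces to Minkowski's inequality when $\tau$ is constant.

We settle the question of the sharp constant in \eqref{eqn: AF} for $k\leq n/2$, and prove \eqref{eqn: Penrose} in full.

\begin{thm}\label{thm: AF}
Let $n\geq3$ and $1\leq k\leq n/2$. If $\Omega\subset\R^{n+1}$ is a bounded, smooth, $(k+1)$-convex open set, then \eqref{eqn: AF} holds. Equality occurs only when $\Omega$ is a ball.
\end{thm}

\begin{thm}\label{thm: Penrose}
Let $n\geq2$. Every spacetime convex surface satisfies \eqref{eqn: Penrose}. Equality occurs only for a round sphere in a hyperplane $\{t=\mathrm{const}\}$.
\end{thm}

\begin{thm}\label{thm: stability}
For a spacetime convex surface put $\chi:=S(\Id-\tau S)^{-1}\geq 0$. Let $\mathcal W$ be the $2$-Monge--Kantorovich distance, for the geodesic distance on $\Sn$, between the uniform probability measure and the image under $\nu$ of the normalized area measure of $\Sigma$. Then
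\begin{align*}
\int_\Sigma\Div_\Sigma\ell\geq n\abs{\Sn}^{\frac1n}\abs{\Sigma}^{1-\frac1n}\Big(1+\frac{n-1}{6n}\mathcal W^2\Big)+\frac14\int_\Sigma\abs{\nabla^\Sigma\tau}^2\tr\chi.
\end{align*}
\end{thm}

Theorem~\ref{thm: AF} does not reach the full conjecture for $k$-convex domains, nor the range $k>n/2$. Theorem~\ref{thm: Penrose} concerns shells in a flat background, and not null hypersurfaces in general spacetimes.

Our setting for Theorem~\ref{thm: AF} resembles that in the work of Jeong and Kitagawa \cite{JK} on transport between convex boundaries with the ambient cost $\abs{x-\xi}^2/2$. Gangbo and McCann \cite{GM} had shown that for this cost a point may split its mass between two destinations, one on the same side as itself and one on the opposite side. In \cite{JK} the same side branch behaves like a classical optimal map, with estimates that need no curvature bounds, so that it remains only to control the opposite branch. There, this branch is excluded by assuming that the transport cost is small. We have no such smallness, and we bound the opposite branch instead. A transport ray which points to the wrong side must leave $\Omega$ again, and its exit point takes up part of the same target mass. The remaining loss depends only on the angle between the normals at coupled points, and an integral identity repays it.

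\subsection{Literature and applications}
Trudinger \cite{Tr} proposed \eqref{eqn: AF} for all $k$-convex domains, with an argument now known to be incomplete (see \cite{GL, CW1}). Besides the star-shaped case, the inequality for $k=1$ is known on outward minimizing domains, by work of Huisken; see \cite{FS, AFM}. Chang and Wang \cite{CW2} and Qiu \cite{Q} transported the solid domain $\Omega$ to a ball to prove the sharp inequality in which area is replaced by the appropriate power of volume. By the isoperimetric inequality, that statement is weaker than \eqref{eqn: AF}. The class in Theorem~\ref{thm: AF} is topologically rich: it contains thin tubes about all closed submanifolds of dimension at most $n-k-1$.

Inequality \eqref{eqn: Penrose} was known for surfaces in a hyperplane \cite{G} and for sections of a light cone (Tod \cite{To} for $n=2$, and \cite{MS1} for all $n$). It was also known for an open class of surfaces when $n=2$ (Mars and Soria \cite{MS1}), and for surfaces whose spatial projection is convex (Brendle and Wang \cite{BW}; see also \cite{MS2}). A general proof by projection was proposed in \cite{G}, and its gap is explained in \cite{Ma, MS1}.

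Transport from submanifolds was used to prove Sobolev inequalities by Castillon \cite{C} and by Brendle and Eichmair \cite{BE}. Pairing the Hessian of a transport potential with a positive tensor of controlled divergence, as we do in Proposition~\ref{prop: shell}, is a device of Serre \cite{S}.

\subsection{Outline}
For Theorem~\ref{thm: AF} we transport the area of $\Sigma$ to that of $\Sn$. Let $\theta$ be the angle between $\nu(x)$ and the same side destination of $x$. Splitting could a priori halve the Jacobian, but we show that it costs at most a factor $\cos^2(\theta/2)$. We then write $\int\sigma_k(S)$ as an integral involving the dual potential, whose integrand gains at least this factor. For $k=1$ the identity is the divergence theorem for the vector field of length $\theta$ which points from $\nu(x)$ toward its destination.

On a shell the density to be transported is arbitrary, and the exit argument is not available. However, the Gauss map lets us use the squared angle between normals as the cost itself, and then mass does not split. The same vector field produces a negative term which absorbs the variation of $\tau$. As in \cite{JK}, the estimate is free of curvature bounds, and so passes from uniformly convex bodies to general ones.

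Section~\ref{section: preliminary} collects algebraic and geometric facts. Section~\ref{section: same side} bounds the splitting. Section~\ref{section: integral} contains the integral estimates, and Section~\ref{section: approximation} removes their auxiliary hypotheses. The theorems are proved in Section~\ref{section: main proof}.

\section{Preliminaries}\label{section: preliminary}
\subsection{Notation and G\aa rding cones}
Integrals are taken with respect to the relevant area measure, and $\Hn$ denotes Hausdorff measure. We identify symmetric endomorphisms with quadratic forms. We write $N|V$ for the restriction of a form $N$ to a subspace $V$, and $\Pi_\xi$ for the orthogonal projection onto $\xi^\perp$. The Hessian $\nabla^2u$ of a semiconvex function is taken in the sense of Alexandrov.

Let $\overline\Gamma_j$ be the set of forms with $\sigma_1,\ldots,\sigma_j\geq0$. We use three standard facts (see \cite{CNS}).
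\begin{enumerate}
\item If $N$ has eigenvalues $\kappa_i$ and orthonormal eigenvectors $e_i$, and $\abs e=1$, then $\sigma_j(N|e^\perp)=\sum_i\inner{e}{e_i}^2\sigma_j(\kappa|i)$, where $\kappa|i$ is the list with $\kappa_i$ omitted.
\item The restriction of a form in $\overline\Gamma_j$ to a hyperplane belongs to $\overline\Gamma_{j-1}$.
\item If $N\in\overline\Gamma_2$ and $\abs e=1$, then $\abs{N(e,e)}\leq\tr N$.
\end{enumerate}

\begin{lem}\label{lem: algebra}
Let $S\in\overline\Gamma_{k+1}$ and $A\geq0$ be forms on $\R^n$, let $\abs e=1$, and put $A':=A|e^\perp$. Write
\begin{align*}
\sigma_k(A+tS)=\sum_{m=0}^ka_mt^m,\qquad\sigma_k((A+tS)|e^\perp)=\sum_{m=0}^kb_mt^m.
\end{align*}
Then $a_m\geq0$ and $b_m\geq0$ for all $m$, while $b_0\leq a_0$ and $b_1\leq2a_1$. Moreover,
\begin{align}
a_0-b_0&\geq\frac{\det A}{\det A'}\,\sigma_{k-1}(A')&&\text{if }A>0,\label{eqn: schur}\\
a_1&\geq\abs{S(e,e)}\,\sigma_{k-1}(A')&&\text{if }Ae=0.\label{eqn: tangent algebra}
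\end{align}
\end{lem}
\begin{proof}
Write $A=\sum_iv_i\otimes v_i$. For an index set $I$, let $v_I$ be the wedge product and $V_I$ the span of the $v_i$ with $i\in I$. Iterating the identity $\sigma_j(N+v\otimes v)=\sigma_j(N)+\abs v^2\sigma_{j-1}(N|v^\perp)$, on $\R^n$ and on $e^\perp$, gives
\begin{align*}
a_m=\sum_{\abs I=k-m}\abs{v_I}^2\sigma_m(S|V_I^\perp),\qquad b_m=\sum_{\abs I=k-m}\abs{v_I\wedge e}^2\sigma_m(S|V_I^\perp\cap e^\perp).
\end{align*}
In each nonzero term, (2) gives $S|V_I^\perp\in\overline\Gamma_{m+1}$ and $S|V_I^\perp\cap e^\perp\in\overline\Gamma_m$. Thus all terms are nonnegative, and $b_0\leq a_0$ because $\abs{v_I\wedge e}\leq\abs{v_I}$.

When $m=1$, (3) shows that the trace of $S$ on a hyperplane of $V_I^\perp$ is at most $2\tr(S|V_I^\perp)$. Hence $b_1\leq2a_1$. If $Ae=0$ then $e\in V_I^\perp$, so (3) also yields \eqref{eqn: tangent algebra}.

Finally, if $A>0$ and $\alpha:=\det A/\det A'$, then $A-\alpha e\otimes e\geq0$. Therefore $a_0=\sigma_k(A-\alpha e\otimes e)+\alpha\sigma_{k-1}(A')\geq b_0+\alpha\sigma_{k-1}(A')$.
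\end{proof}

\subsection{Geometry of null shells}
Let $\Sigma$ be given by \eqref{eqn: shell}. For $v$ tangent to $\partial K$ we have
\begin{align*}
dX(v)=d\tau(v)\,\lbar+(0,(\Id-\tau S)v).
\end{align*}
Thus $dX(v)\mapsto(\Id-\tau S)v$ is an isometry of $T\Sigma$ onto $\nu^\perp$, and we use it to identify these spaces. Since $d\lbar(v)=(0,-Sv)$, we find $\Div_\Sigma\lbar=-\tr\chi$. We write
\begin{align}\label{eqn: T}
w:=\nabla^\Sigma\tau,\qquad\T:=(\tr\chi)\Id-\chi,\qquad\text{so that}\quad0\leq\T\leq(\tr\chi)\Id.
\end{align}
The following formula appears in \cite{MS1}. We include its short proof.

\begin{lem}\label{lem: mass}
We have $\int_\Sigma\Div_\Sigma\ell=\int_\Sigma(1+\abs w^2)\tr\chi$.
\end{lem}
\begin{proof}
The tangential part of $\partial_t$ is $-\nabla^\Sigma\tau$. The relations $\inner{\partial_t}{\lbar}=\inner{\partial_t}{\partial_t}=-1$ then give
\begin{align*}
\partial_t=-\nabla^\Sigma\tau+\tfrac12(1+\abs w^2)\lbar+\tfrac12\ell.
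\end{align*}
Applying $\Div_\Sigma$, we obtain $\Div_\Sigma\ell=2\Delta_\Sigma\tau+(1+\abs w^2)\tr\chi$. Now integrate.
\end{proof}

If $S>0$, we parametrize $\Sigma$ by $\xi=\nu\in\Sn$. Let $h_K$ be the support function of $K$ and $\nabla$ the connection of $\Sn$. Then $S^{-1}=\nabla^2h_K+h_K\Id$ is a Codazzi tensor. With $B:=S^{-1}-\tau\Id>0$, the area element of $\Sigma$ is $\det B\,d\xi$, while $\chi=B^{-1}$ and $w=B^{-1}\nabla\tau$.

\begin{lem}\label{lem: cofactor}
If $S>0$, then $\Div\big((\det B)B^{-1}\big)=-(\det B)\,\T w$ on $\Sn$.
\end{lem}
\begin{proof}
The Codazzi equation gives $\nabla_bB_{ia}-\nabla_iB_{ab}=-\tau_b\delta_{ia}+\tau_i\delta_{ab}$. Writing $B^{ij}$ for the entries of $B^{-1}$, we compute
\begin{align*}
\nabla_i\big((\det B)B^{ij}\big)&=(\det B)B^{jb}B^{ia}(\nabla_bB_{ia}-\nabla_iB_{ab})\\
&=-(\det B)\big((\tr\chi)w-\chi w\big)^j.\qedhere
\end{align*}
\end{proof}

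\section{Same side properties for dual potential functions}\label{section: same side}
In this section $\Omega$ is any bounded open set with smooth boundary $\Sigma$, scaled so that $\abs\Sigma=\abs{\Sn}$. No curvature condition is imposed.

Let $\gamma$ be an optimal plan from $\Hn$ on $\Sigma$ to $\Hn$ on $\Sn$ for the cost $\abs{x-\xi}^2/2$. By Kantorovich duality \cite[Theorem 5.10]{V}, there is a continuous function $h$ on $\Sn$ with the following property. If we set, for $x\in\R^{n+1}$,
\begin{align*}
U(x):=\max_{\xi\in\Sn}\big(\inner{x}{\xi}-h(\xi)\big)
\end{align*}
and let $G(x)$ be the set of maximizers, then $\xi\in G(x)$ for $\gamma$-a.e. $(x,\xi)$. The function $U$ is convex and $1$-Lipschitz, and $u:=U|_\Sigma$ is semiconvex. Where $u$ is differentiable we write
\begin{align*}
\nabla u=(\sin\theta)\,e,\qquad\abs e=1,\qquad\theta\in[0,\tfrac\pi2],\qquad c:=\cos\theta.
\end{align*}

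We first record that transport rays extend to infinity and spread apart.

\begin{lem}\label{lem: rays}
Let $\xi\in G(x)$, $\eta\in G(y)$, and $d,d'>0$. Then $G(x+d\xi)=\{\xi\}$. If $U(y)\leq U(x)$, then
\begin{align*}
\abs{(x+d\xi)-(y+d'\eta)}\geq\abs{\Pi_\eta(x-y)}.
\end{align*}
\end{lem}
\begin{proof}
We have $U(x+d\xi)\geq\inner{x+d\xi}{\xi}-h(\xi)=U(x)+d$, with equality since $U$ is $1$-Lipschitz. If $\xi'\in G(x+d\xi)$, then $U(x)\geq U(x+d\xi)-d\inner{\xi}{\xi'}$, which forces $\xi'=\xi$.

Thus $U$ increases at unit speed along both rays. It follows that the nearest point projection onto the convex set $\{U\leq U(x)\}$ sends $x+d\xi$ to $x$. It sends $y+d'\eta$ to $y+a\eta$, where $a=\min(d',U(x)-U(y))$. This projection is $1$-Lipschitz, and $\abs{x-y-a\eta}\geq\abs{\Pi_\eta(x-y)}$.
\end{proof}

\begin{prop}[Jacobian estimate with splitting]\label{prop: splitting}
There is a measurable function $J$ on $\Sigma$ such that at almost every point
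\begin{align}\label{eqn: J bound}
J\geq\frac{1+c}{2},
\end{align}
and one of the following holds.
\begin{enumerate}
\item[(a)] $c>0$, and for some $t\in\{c,-c\}$ the form $A:=\nabla^2u+tS$ satisfies $A\geq0$ and $J=(\det A)/c$.
\item[(b)] $c=0$, and the form $A:=\nabla^2u$ satisfies $A\geq0$, $Ae=0$, and $J=\abs{S(e,e)}\det(A|e^\perp)$.
\end{enumerate}
Moreover, if $J\leq1$ almost everywhere, then $J=1$ almost everywhere.
\end{prop}
\begin{proof}
By Alexandrov's theorem there is a Borel set $\Sigma'$ of full measure at whose points $u$ has a second order expansion and $\nabla u$ is differentiable relative to its domain. If $x\in\Sigma'$ and $\xi\in G(x)$, then $u-\inner{\cdot}{\xi}$ has a minimum on $\Sigma$ at $x$. Hence $\xi$ is one of the two points
\begin{align*}
\xi_\pm(x):=\nabla u\pm c\nu,
\end{align*}
and $\nabla^2u+\inner{\xi}{\nu}S\geq0$. Here $\xi_+$ is the same side branch, and $\xi_-$ is the opposite one.

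The maps $\xi_\pm$ are differentiable relative to each of the sets $\Sigma'\cap\{c>0\}$ and $\Sigma'\cap\{c=0\}$. They are therefore Lipschitz on the pieces of a countable partition of $\Sigma'$, and the area formula applies. Let $J_\pm$ be their Jacobians.

Where $c>0$, the part of $d\xi_\pm$ tangent to $\Sigma$ is $\nabla^2u\pm cS$, and the projection of $\xi_\pm^\perp$ onto $\nu^\perp$ has Jacobian $c$. So $J_\pm=\abs{\det(\nabla^2u\pm cS)}/c$. At almost every point of $\{c=0\}$, differentiating $\abs{\nabla u}=1$ gives $(\nabla^2u)e=0$. There $d\xi_\pm(v)=(\nabla^2u)v-S(e,v)\nu$, so $J_\pm$ is given by the formula in (b).

We can write $\gamma=\sum_\pm(\Id\times\xi_\pm)_\sharp(f_\pm\Hn)$, where $f_\pm\geq0$ and $f_++f_-=1$. We may assume that $f_\pm(x)>0$ only if $\xi_\pm(x)\in G(x)$, and that $f_-=0$ where $c=0$. The second marginal of $\gamma$ is $\Hn$, so for compact $E\subset\Sigma'$,
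\begin{align*}
\int_Ef_\pm\leq\Hn(\xi_\pm(E))\leq\int_EJ_\pm.
\end{align*}
Thus $J_\pm\geq f_\pm$ almost everywhere. Let $J$ be the largest of those $J_\pm$ for which $f_\pm>0$. Then (a) or (b) holds, and $J\geq1$ almost everywhere outside the splitting set
\begin{align*}
D:=\{x\in\Sigma'\mid f_+(x)f_-(x)>0\}.
\end{align*}
To prove \eqref{eqn: J bound} it now suffices to show
\begin{align}\label{eqn: opposite branch}
J_-\geq f_-+c\qquad\text{a.e. on }D,
\end{align}
since then $J_++J_-\geq1+c$ on $D$.

Fix $\epsilon\in(0,1)$. On $D$ the vector $\xi_-$ is transversal to $\Sigma$. By Lusin's theorem and subdivision, $D$ is therefore covered up to a null set by countably many compact sets $F\subset D$ with the following properties. The map $\xi_-$ is continuous on $F$, and there is a unit vector $\xi_0$ such that for all distinct $x,y\in F$,
\begin{align}\label{eqn: small piece}
\abs{\Pi_{\xi_-(y)}(x-y)}\geq(1-\epsilon)\abs{\Pi_{\xi_0}(x-y)}>0,\qquad\abs{\inner{\xi_0}{\nu(x)}}\geq(1-\epsilon)c(x).
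\end{align}
For a compact set $E\subset F$, consider the $\sigma$-compact set
\begin{align*}
E':=\Sigma\cap\{x+d\xi_-(x)\mid x\in E,\ d>0\}.
\end{align*}
For $x\in E$ we have $\inner{\xi_-}{\nu}=-c<0$, so the ray from $x$ in the direction $\xi_-(x)$ enters $\Omega$. As $\Omega$ is bounded, the ray meets $\Sigma$ again, and we choose one such point $x'\in E'$. By Lemma~\ref{lem: rays} and \eqref{eqn: small piece}, the map $x'\mapsto\Pi_{\xi_0}x$ is well defined and $(1-\epsilon)^{-1}$-Lipschitz. Consequently
\begin{align}\label{eqn: exit area}
\Hn(E')\geq(1-\epsilon)^n\Hn(\Pi_{\xi_0}E)\geq(1-\epsilon)^{n+1}\int_Ec.
\end{align}

Lemma~\ref{lem: rays} also shows that $G$ is single valued on $E'$, with values in $\xi_-(E)$. So $E'$ is disjoint from $D$, and $\gamma$ sends all the mass of $E'$ into $\xi_-(E)$. Hence
\begin{align*}
\int_EJ_-\geq\Hn(\xi_-(E))=\gamma(\Sigma\times\xi_-(E))\geq\int_Ef_-+\Hn(E').
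\end{align*}
Since $E$ and $\epsilon$ are arbitrary, this and \eqref{eqn: exit area} prove \eqref{eqn: opposite branch}.

For the last assertion, suppose $D$ has positive measure and take $E$ as above with positive measure. Put $E'':=E'\cap\Sigma'$ and $Z:=G(E'')\subset\xi_-(E)$. Counting the mass sent to $Z$ gives
\begin{align*}
\int_{E''}J\geq\Hn(Z)\geq\Hn(E'')+\int_{E\cap\xi_-^{-1}(Z)}f_-.
\end{align*}
By \eqref{eqn: exit area}, $Z$ has positive measure. The map $\xi_-$ sends null subsets of $E$ to null sets, so the last integral is positive. Thus $J>1$ on a set of positive measure. It follows that if $J\leq1$ almost everywhere, then $D$ is null and $J=1$ almost everywhere.
\end{proof}

\section{Integral estimates}\label{section: integral}
\subsection{Closed hypersurfaces}
Let $x\in\Sigma=\partial\Omega$, let $M$ be a symmetric form on $T_x\Sigma$, and let $p=se\in T_x\Sigma$. Here $\abs e=1$, $s=\sin\theta<1$, and $c=\cos\theta>0$. Put
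\begin{align*}
P(t):=\sigma_k(M+tS),\qquad Q(t):=\sigma_k((M+tS)|e^\perp),\qquad R:=\sqrt{s^2+t^2},
\end{align*}
and define
\begin{align*}
\I(p,M):=\frac{P(c)-s^2Q(c)}{c}+(k+1)s^2\int_c^\infty Q(t)R^{-k-3}\,dt.
\end{align*}
The quantity $s^2Q(t)$ is quadratic in $p$. Thus $\I$ is a linear combination of the minors of $M$ of order at most $k$, with coefficients continuous on $\{\abs p<1\}$.

The next identity plays the role of the recursive integrations by parts in \cite{CW2, Q}.

\begin{lem}\label{lem: identity}
If $v\in C^\infty(\Sigma)$ and $\abs{\nabla v}<1$, then $\int_\Sigma\sigma_k(S)=\int_\Sigma\I(\nabla v,\nabla^2v)$.
\end{lem}
\begin{proof}
Write $p=\nabla v$ and $M=\nabla^2v$. On $\Sigma\times\R$, with its product volume form $\omega$, consider the maps
\begin{align*}
\Phi(x,t):=p+t\nu,\qquad\Psi_\lambda(x,t):=x+\lambda\Phi(x,t),
\end{align*}
and note that $\abs\Phi=R$. At a given point let $\kappa_i$ and $e_i$ be the eigenvalues and orthonormal eigenvectors of $M+tS$, and put $E_i:=e_i+S(p,e_i)\partial_t$. Then $d\Phi(E_i)=\kappa_ie_i$ and $d\Phi(\partial_t)=\nu$. Hence, with compatible orientations,
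\begin{align*}
\Psi_\lambda^*\mathrm{vol}=\lambda\prod_i(1+\lambda\kappa_i)\,\omega.
\end{align*}

Let $\alpha_\lambda$ be the $n$-form $\mathrm{vol}(\Phi,d\Psi_\lambda\,\cdot,\ldots,d\Psi_\lambda\,\cdot)$. Since $\Phi=\partial_\lambda\Psi_\lambda$, Cartan's formula gives $d\alpha_\lambda=\partial_\lambda\Psi_\lambda^*\mathrm{vol}$. The coefficient of $\lambda^k$ in $\alpha_\lambda$ is $\iota_Y\omega$, for the smooth vector field
\begin{align*}
Y=tP\,\partial_t+\sum_i\inner{p}{e_i}\sigma_{k-1}(\kappa|i)\,E_i.
\end{align*}
Comparing coefficients of $\lambda^k$, we find $\Div Y=(k+1)P$. Since $\kappa_i\sigma_{k-1}(\kappa|i)=P-\sigma_k(\kappa|i)$, we also have
\begin{align*}
Y(R^2/2)=\inner{\Phi}{d\Phi(Y)}=R^2P-s^2Q.
\end{align*}
Therefore $\Div(R^{-k-1}Y)=(k+1)s^2QR^{-k-3}$.

For $r\geq1$ the set $\{R=r,\ t>0\}$ is a graph over $\Sigma$, and the upward flux of $R^{-k-1}Y$ through it is
\begin{align*}
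\int_\Sigma r^{-k-1}\frac{r^2P(t)-s^2Q(t)}{t},\qquad t=\sqrt{r^2-s^2}.
\end{align*}
At $r=1$ we have $t=c$, and as $r\to\infty$ the flux tends to $\int_\Sigma\sigma_k(S)$. The divergence theorem finishes the proof.
\end{proof}

The gain that will offset \eqref{eqn: J bound} is measured by
\begin{align*}
W_k(\theta):=c+(k+1)s^2\int_c^\infty R^{-k-3}dt=\frac{k}{s^k}\int_0^\theta\sin^{k-1}\phi\,d\phi=\int_0^1\frac{dz}{\sqrt{1-s^2z^{2/k}}}.
\end{align*}
The second expression comes from the substitution $t=s\cot\phi$ and an integration by parts, and the third from $z=(\sin\phi/s)^k$. Thus $W_k$ is continuous on $[0,\frac\pi2]$, increases with $k$, and exceeds $1$ when $\theta>0$. Moreover,
\begin{align*}
W_2=\frac{2}{1+c},\qquad W_1^2=\frac{\theta^2}{\sin^2\theta}\geq\frac{1}{\cos^2(\theta/2)}=\frac2{1+c}.
\end{align*}
It follows that for $n\geq3$ and $1\leq k\leq n/2$,
\begin{align}\label{eqn: gain}
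W_k^{n-k}\Big(\frac{1+c}{2}\Big)^k\geq1.
\end{align}
This is the only step that needs the restriction $k\leq n/2$.

\begin{lem}\label{lem: pointwise}
Suppose $S\in\overline\Gamma_{k+1}$, and $A:=M+t_0S\geq0$ for some $t_0\in[-c,c]$. With $a_m$ and $b_m$ as in Lemma~\ref{lem: algebra},
\begin{align*}
\I(p,M)\geq\frac{a_0-b_0}{c}+W_k(\theta)\,b_0+\Big(1-\frac{\abs{t_0}}{c}\Big)a_1\geq0.
\end{align*}
\end{lem}
\begin{proof}
The measure $d\mu:=(k+1)tR^{-k-3}dt$ is a probability measure on $[c,\infty)$. With $\phi_m(t):=(t-t_0)^m/t$, we can write
\begin{align*}
\I(p,M)=\sum_{m=0}^k\Big[a_m\phi_m(c)+s^2b_m\int(\phi_m-\phi_m(c))\,d\mu\Big].
\end{align*}
The term $m=0$ equals $(a_0-b_0)/c+W_kb_0$. For $m\geq2$ the function $\phi_m$ is nonnegative and nondecreasing on $[c,\infty)$, because $\abs{t_0}\leq c$. So these terms are nonnegative.

For $m=1$, put $\delta:=\abs{t_0}/c$. If $t_0\geq0$, then $\phi_1$ is nondecreasing and the term is at least $(1-\delta)a_1$. If $t_0<0$, then $\phi_1\geq1$ and $\phi_1(c)=1+\delta$. The term is then at least $(1+\delta)a_1-\delta b_1$, which is at least $(1-\delta)a_1$ since $b_1\leq2a_1$.
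\end{proof}

\begin{rmk}\label{rmk: k=1}
When $k=1$ we have $\I(\nabla v,\nabla^2v)=\tr S+\Div(\theta e)$. In terms of $A=\nabla^2v+cS$, this equals
\begin{align*}
\frac{A(e,e)}{\cos\theta}+\frac{\theta}{\sin\theta}\tr(A|e^\perp)+(1-\theta\cot\theta)\tr(S|e^\perp).
\end{align*}
Lemma~\ref{lem: pointwise} with $t_0=c$ discards the last term. On a shell we keep its analogue, and use it to absorb the divergence computed in Lemma~\ref{lem: cofactor}.
\end{rmk}

\subsection{Uniformly convex shells}
We use the following special case of the theorems of McCann \cite{Mc} and of Cordero-Erausquin, McCann, and Schmuckenschl\"ager \cite[Proposition 4.1 and Theorem 4.2]{CMS}.

Let $f>0$ be continuous on $\Sn$, with mean value $\rho^n$. There is a semiconvex function $\psi$ such that $\xi\mapsto\exp_\xi\nabla\psi$ is the optimal map from $f\,d\xi$ to $\rho^nd\xi$ for the squared geodesic distance. Write $\nabla\psi=\theta e$ with $\theta\geq0$ and $\abs e=1$. Then almost everywhere $\theta<\pi$, and
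\begin{equation}\label{eqn: CMS}
\begin{gathered}
A:=\nabla^2\psi+e\otimes e+\theta\cot\theta\,(\Id-e\otimes e)\geq0,\\
f=\rho^n\Big(\frac{\sin\theta}{\theta}\Big)^{n-1}\det A.
\end{gathered}
\end{equation}

\begin{prop}\label{prop: shell}
Let $\Sigma$ be a spacetime convex surface with $S>0$, and put $\rho:=(\abs\Sigma/\abs{\Sn})^{1/n}$. Then
\begin{align}\label{eqn: shell estimate}
\int_\Sigma\Big(\tr\chi+\frac34\T(w,w)\Big)\geq\frac{n\abs\Sigma}{\rho}\Big(1+\frac{n-1}{6n}\mathcal W^2\Big).
\end{align}
\end{prop}
\begin{proof}
Apply \eqref{eqn: CMS} with $f=\det B$, so that $\int_\Sigma\theta^2=\abs\Sigma\,\mathcal W^2$. On $[0,\pi)$ we have
\begin{align*}
\log\frac{\theta}{\sin\theta}\geq\frac{\theta^2}{6},\qquad1-\theta\cot\theta\geq\frac{\theta^2}{3},
\end{align*}
as both left hand sides have power series with nonnegative coefficients. Since $\chi=B^{-1}>0$ and $A\geq0$, the arithmetic-geometric mean inequality gives
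\begin{align}\label{eqn: shell lower}
\tr(\chi A)\geq n\Big(\frac{\det A}{\det B}\Big)^{\frac1n}=\frac n\rho\Big(\frac{\theta}{\sin\theta}\Big)^{\frac{n-1}{n}}\geq\frac n\rho\Big(1+\frac{n-1}{6n}\theta^2\Big).
\end{align}
On the other hand, by the definition of $A$,
\begin{align*}
\tr(\chi A)=\tr(\chi\nabla^2\psi)+\tr\chi-(1-\theta\cot\theta)\T(e,e).
\end{align*}

The singular part of the distributional Hessian of $\psi$ is nonnegative. Hence by Lemma~\ref{lem: cofactor},
\begin{align*}
\int_\Sigma\tr(\chi\nabla^2\psi)\leq-\int_{\Sn}\inner{\Div((\det B)B^{-1})}{\nabla\psi}\,d\xi=\int_\Sigma\theta\,\T(w,e).
\end{align*}
As $\T\geq0$, we have $\theta\,\T(w,e)\leq\frac{\theta^2}{3}\T(e,e)+\frac34\T(w,w)$. Therefore
\begin{align*}
\int_\Sigma\tr(\chi A)\leq\int_\Sigma\Big(\tr\chi+\frac34\T(w,w)\Big),
\end{align*}
and integrating \eqref{eqn: shell lower} completes the proof.
\end{proof}

\section{Approximation}\label{section: approximation}
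The potential $u$ of Section~\ref{section: same side} is only semiconvex, so Lemma~\ref{lem: identity} does not apply to it directly. We smooth it by the Riemannian convolution of Greene and Wu \cite{GW}.

\begin{lem}\label{lem: smoothing}
Suppose $\Omega$ is $(k+1)$-convex and $\abs\Sigma=\abs{\Sn}$. For every $\lambda\in(0,1)$,
\begin{align*}
\int_\Sigma\sigma_k(S)\geq\int_\Sigma\I(\lambda\nabla u,\lambda\nabla^2u).
\end{align*}
\end{lem}
\begin{proof}
Let $\varphi\geq0$ be a smooth, compactly supported radial function on $\R^n$ with integral $1$. For small $\epsilon>0$ put
\begin{align*}
u_\epsilon(x):=\int_{T_x\Sigma}u(\exp_x\epsilon z)\varphi(z)\,dz.
\end{align*}
Then $u_\epsilon$ is smooth. Its first and second derivatives converge to those of $u$ at every point where $u$ has a second order expansion.

In a local orthonormal frame, the maps $F_z:=\exp_{(\cdot)}(\epsilon z)$ are within $O(\epsilon)$ of the identity in $C^2$, uniformly for $z$ in the support of $\varphi$. Fix $x$, choose $\xi_z\in G(F_z(x))$ measurably, and let $\bar\xi:=\int\xi_z\varphi(z)\,dz$, so that $\abs{\bar\xi}\leq1$. The smooth function
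\begin{align*}
y\mapsto\int\big(\inner{F_z(y)}{\xi_z}-h(\xi_z)\big)\varphi(z)\,dz
\end{align*}
touches $u_\epsilon$ from below at $x$. Hence at $x$, with $C$ independent of $x$ and $\epsilon$,
\begin{align*}
\abs{\nabla u_\epsilon-\Pi_\nu\bar\xi}\leq C\epsilon,\qquad\nabla^2u_\epsilon+\inner{\bar\xi}{\nu}S\geq-C\epsilon\,\Id.
\end{align*}

Write $p_\epsilon:=\lambda\nabla u_\epsilon$, $M_\epsilon:=\lambda\nabla^2u_\epsilon$, and $t_0:=\lambda\inner{\bar\xi}{\nu}$. For small $\epsilon$ we have $\abs{p_\epsilon}^2+t_0^2\leq\lambda<1$. Thus Lemma~\ref{lem: pointwise} gives $\I(p_\epsilon,M_\epsilon+C\epsilon\Id)\geq0$ on $\Sigma$.

Choose $C_1$, independent of $\epsilon$, with $M_\epsilon+C_1\Id\geq\Id$. Every minor of this form is bounded by its determinant. Since $\I$ is a combination of minors with bounded coefficients,
\begin{align*}
\abs{\I(p_\epsilon,M_\epsilon+C\epsilon\Id)-\I(p_\epsilon,M_\epsilon)}\leq C_\lambda\,\epsilon\det(M_\epsilon+C_1\Id).
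\end{align*}
The integral of this determinant is bounded uniformly in $\epsilon$. Indeed, in a coordinate ball $M_\epsilon+C_1\Id$ is dominated by the Euclidean Hessian of a convex function $\lambda u_\epsilon+C_2\abs x^2$, whose gradient image lies in a fixed ball.

Lemma~\ref{lem: identity} now shows that $\int_\Sigma\I(p_\epsilon,M_\epsilon+C\epsilon\Id)\to\int_\Sigma\sigma_k(S)$. The claim follows from Fatou's lemma.
\end{proof}

Next we approximate the convex body which generates a shell.

\begin{lem}\label{lem: general shell}
Estimate \eqref{eqn: shell estimate} holds for every spacetime convex surface.
\end{lem}
\begin{proof}
Place the origin in the interior of $K$, and let $j$ be the gauge function of $K$. It is convex, and smooth away from the origin. For small $\epsilon>0$ the bodies $K_\epsilon:=\{j+\epsilon\abs x^2\leq1\}$ have smooth boundaries with positive definite shape operators $S_\epsilon$. As radial graphs, these boundaries converge smoothly to $\partial K$.

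Transfer $\tau$ to $\partial K_\epsilon$ by radial projection. Then $\Id-\tau S_\epsilon>0$ for small $\epsilon$, so Proposition~\ref{prop: shell} applies. The induced metrics, the normals, and the tensors $\chi$, $\T$, and $w$ converge uniformly. Hence both sides of \eqref{eqn: shell estimate} converge as $\epsilon\to0$.
\end{proof}

\section{Proof of Main Theorems}\label{section: main proof}
\begin{proof}[Proof of Theorem~\ref{thm: AF}]
By scaling we may assume $\abs\Sigma=\abs{\Sn}$. Fix a point at which Proposition~\ref{prop: splitting} holds, and let $A$, $J$, and $t$ be as given there, with $t=0$ in case (b). Since $J>0$, the form $A'=A|e^\perp$ is positive definite. Put $\beta:=J/\det A'$.

Apply Lemma~\ref{lem: pointwise} to $(\lambda\nabla u,\lambda\nabla^2u)$ with $t_0=\lambda t$, and let $\lambda\nearrow1$. Using \eqref{eqn: schur} in case (a) and \eqref{eqn: tangent algebra} in case (b), and then Maclaurin's inequality, we obtain
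\begin{align*}
\liminf_{\lambda\nearrow1}\I(\lambda\nabla u,\lambda\nabla^2u)&\geq\beta\sigma_{k-1}(A')+W_k\sigma_k(A')\\
&=W_k\,\sigma_k\big(\diag(\beta/W_k,A')\big)\geq\binom nkJ^{\frac kn}W_k^{1-\frac kn}.
\end{align*}
The functions $\I(\lambda\nabla u,\lambda\nabla^2u)$ are nonnegative. So Lemma~\ref{lem: smoothing} and Fatou's lemma give
\begin{align*}
\int_\Sigma\sigma_k(S)\geq\binom nk\int_\Sigma J^{\frac kn}W_k^{1-\frac kn}.
\end{align*}
By \eqref{eqn: J bound} and \eqref{eqn: gain} the last integrand is at least $1$, which proves \eqref{eqn: AF}.

Suppose equality holds. Then $J^kW_k^{n-k}=1$ almost everywhere. Thus $J\leq1$ almost everywhere, and Proposition~\ref{prop: splitting} gives $J=1$. It follows that $W_k=1$, so $\theta=0$ almost everywhere and $u$ is locally constant.

Now $A=\pm S$ is positive definite with determinant $1$, and $\tr S\geq0$ forces $A=S$. Maclaurin's inequality gives $\sigma_k(S)\geq\binom nk$, and equality of the integrals forces $S=\Id$. Each component of $\Sigma$ is therefore a unit sphere. Since $\abs\Sigma=\abs{\Sn}$, there is only one component.
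\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: stability}]
By Lemma~\ref{lem: mass} and \eqref{eqn: T},
\begin{align*}
\int_\Sigma\Div_\Sigma\ell\geq\int_\Sigma\Big(\tr\chi+\frac34\T(w,w)\Big)+\frac14\int_\Sigma\abs w^2\tr\chi.
\end{align*}
Now apply Lemma~\ref{lem: general shell}, noting that $\abs\Sigma/\rho=\abs{\Sn}^{1/n}\abs\Sigma^{1-1/n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: Penrose}]
The inequality is contained in Theorem~\ref{thm: stability}. If equality holds, then $\mathcal W=0$ and $\abs w^2\tr\chi\equiv0$.

The first condition says that $\nu$ pushes the area measure of $\Sigma$ forward to $\rho^nd\xi$. The Jacobian of $\nu\colon\Sigma\to\Sn$ is $\det\chi$. By Sard's theorem the set $\{\det\chi=0\}$ has null image, so it has zero area. On its complement $\nu$ is injective, by the convexity of $K$. Hence $\det\chi=\rho^{-n}$ almost everywhere, and everywhere by continuity.

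In particular $\tr\chi>0$, so $w=0$ and $\tau$ is constant. Then $\Sigma$ is a hypersurface of a hyperplane $\{t=\mathrm{const}\}$, with shape operator $\chi$, and $\int_\Sigma\tr\chi=n\abs\Sigma/\rho$. The equality case of the arithmetic-geometric mean inequality gives $\chi=\rho^{-1}\Id$, so $\Sigma$ is a round sphere.
\end{proof}

\end{document}
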